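\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{Def}{\bf Definition}[section]
\newtheorem*{pf}{\sc Proof}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}

\title{The symmetry of minimal hypersurfaces\\ with two sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Write the points of $\R^{n+1}$, $n\ge2$, as $X=(x,z)$ with $x\in\R^n$. For
$0\le\theta<\pi/2$ let $C_\theta$ be the varifold sum of the hyperplanes
$z=\pm x_1\tan\theta$, so that $C_0$ is a hyperplane of multiplicity two. Let
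$\M_n$ be the class of connected properly embedded minimal hypersurfaces of
Euclidean volume growth whose tangent cones at infinity are all congruent to
one $C_\theta$. The catenoid and Scherk's singly periodic surfaces lie in
$\M_2$. Each of them is a {\itshape bigraph}: it is invariant under reflection
in a hyperplane, and its part on either side is a graph over an open subset of
that hyperplane.

Is every $M\in\M_n$ a bigraph? Schoen \cite{Sc} proved this, and deduced that
$M$ is a catenoid, when $M$ has two ends that are regular at infinity. For
$n=2$ the question is part of the Scherk uniqueness conjecture of Meeks. That
conjecture was proved for surfaces with infinite symmetry group by Meeks and
Wolf \cite{MW}, and recently in general by Bi \cite{Bi}. For $n\ge3$ the class
is much larger. Besides catenoids and products with Euclidean factors, it
contains Pacard's families of $(n-1)$-periodic hypersurfaces \cite{Pa}. The
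necks joining the two sheets may run out to infinity, and no asymptotic
expansion is available with which to start the method of moving planes.

The question has a compact counterpart, for minimal hypersurfaces of $S^n$
close to the sum of two equators. Many examples near a double equator have been
found by Kapouleas \cite{Ka}, by Kapouleas and Zou \cite{KZ}, and by Karpukhin,
Kusner, McGrath and Stern \cite{KKMS}. These constructions impose the reflection
that exchanges the sheets, and one may ask whether it is forced. To our
knowledge this, and the Euclidean question for $n\ge3$, were open. We answer
both in every dimension, with no assumption on topology, index or rate of
convergence.

\begin{thm}\label{euclid}
Every $M\in\M_n$ is a bigraph. If $\theta>0$, then $M$ is a bigraph over each of
two perpendicular hyperplanes.
\end{thm}

Only the case $n\ge3$ is new. The theorem does not classify $\M_n$, and its
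hypothesis concerns all the tangent cones at infinity. That hypothesis holds,
for instance, if $M$ has density two at infinity and $|z|=o(|X|)$ on $M$.
Colding and Minicozzi \cite{CM} showed that a proper minimal hypersurface in a
slab has finite, and hence integer, density at infinity. Density one gives a
hyperplane, and Theorem \ref{euclid} describes the next case.

We call a hypersurface of $S^n$ a bigraph if the cone over it is one.

\begin{thm}\label{sphere}
Let $\Sigma_k\subset S^n$, $n\ge3$, be closed embedded minimal hypersurfaces
that converge as varifolds to the sum of two equators, distinct or not. Then
$\Sigma_k$ is a bigraph for all large $k$.
\end{thm}

In $S^3$ this has consequences for area and spectrum. The areas of the examples
in \cite{Ka,KKMS} accumulate at $8\pi$. We show that areas can approach this
value only from below.

\begin{thm}\label{gap}
There are $\ve>0$ and $g_0$ such that every closed embedded minimal surface in
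$S^3$ of area less than $8\pi+\ve$ and genus at least $g_0$ is a bigraph, has
first Laplace eigenvalue $2$, and has area less than $8\pi$. No closed embedded
minimal surface in $S^3$ has area in $(8\pi,8\pi+\ve)$.
\end{thm}

\noindent
The eigenvalue $2$ is the one predicted by Yau's conjecture. Choe and Soret
\cite{CS} obtained it for surfaces with large reflection groups.

One step of our proof parallels an idea of Collin, Kusner, Meeks and Rosenberg
\cite{CKMR}. On a minimal surface in $\R^3$, the function $\ln|x|$ fails to be
harmonic by at most $|\nabla_Mz|^2/|x|^2$. A concave function of the height
absorbs this error, and so $\ln|x|-z^2$ is superharmonic on every minimal
surface in $\{|x|\ge1\}$. A similar mechanism applies to pairs of points.
Reflection in a curved mirror does not preserve minimality. But if the mirror is
the graph of a small superharmonic function, the unfavorable part of the error
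is again bounded by a multiple of $|\nabla_Mz|^2$, and a term quadratic in the
height absorbs it. As a result the midpoints of the vertical chords of $M$
behave like the graph of a harmonic function, however the necks are arranged.

Several ideas are borrowed. The midpoint function is a variant of the
Alexandrov function of Korevaar, Kusner and Solomon \cite{KKS}. The height term
enters through balls of variable radius, as in Caffarelli \cite{Ca}, in a
two-point maximum principle of the kind used by Brendle \cite{Br}. The passage
from a harmonic limit to rigidity follows Savin's improvement of flatness
\cite{Sa}.

Section 2 develops reflection in curved mirrors and shows that limits of
midpoint functions are subharmonic. Section 3 shows that they are harmonic when
there are two sheets, and proves the three theorems. We use the monotonicity
formula and Allard's compactness and regularity theorems \cite{Al} throughout.
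We also use a theorem of White \cite{Wh}: if stationary integral varifolds
converge and their associated flat chains mod $2$ are cycles, then these chains
converge to the chain associated with the limit.

\section{Reflection in curved mirrors}

Let $e$ be the upward unit vector and $D_r(x)$ the open ball in $\R^n$, with
$D_r=D_r(0)$.

\begin{Def}
A {\itshape layer} over an open set $U\subset\R^n$ is an open set
$\Om\subset U\times\R$ on which $z$ is bounded, and whose boundary $M$ in
$U\times\R$ is a smooth embedded minimal hypersurface with $\Om$ on exactly one
side. We write $\nu$ for the outward normal and $\nu_z=\nu\cdot e$. The
{\itshape midpoint functions} of $\Om$ are
\begin{align*}
\al^+(x)&=\sup\{(s+t)/2\mid (x,s)\in\Om,\ (x,t)\notin\ov\Om,\ s>t\},\\
\al^-(x)&=\inf\{(s+t)/2\mid (x,s)\in\Om,\ (x,t)\notin\ov\Om,\ s<t\},
\end{align*}
with $\sup\emptyset=-\infty$ and $\inf\emptyset=+\infty$.
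\end{Def}

By analyticity a vertical line meets $M$ in finitely many points. So if the line
over $x$ meets $\Om$ in a set of heights with infimum $z^-(x)$ and supremum
$z^+(x)$, then
\begin{equation}\label{mid}
z^-\le\al^-\le\tfrac12(z^-+z^+)\le\al^+\le z^+\quad\text{at }x.
\end{equation}
On other lines we put $z^\pm=\mp\infty$.

Let $W_\theta=\{|z|\le|x_1|\tan\theta\}$. For layers over $U$ we write
$\Om_k\to W_\theta$ if the following hold. Over each compact subset of $U$ we
have $|z|\le|x_1|\tan\theta+o(1)$ on $\Om_k$. If $\theta>0$, then over each
compact subset of $U\cap\{x_1\neq0\}$ the set $\Om_k$ is eventually the region
between two graphs converging smoothly to $\pm|x_1|\tan\theta$.

The {\itshape upper limit} of functions $f_k$ is
$f(x)=\sup\{\limsup f_k(x_k)\mid x_k\to x\}$. It is upper semicontinuous, and
$\limsup_k\sup_Af_k\le\max_Af$ for compact $A$. We always pass to a subsequence
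along which the closed subgraphs of the $f_k$ converge. Then each $x$ is the
limit of points $x_k$ with $f_k(x_k)\to f(x)$. Finally, put
$$
\LL=\cos^2\theta\,\partial_1^2+\partial_2^2+\dots+\partial_n^2 .
$$

\begin{lem}\label{sub}
Suppose $\Om_k\to W_\theta$ and $\al_k^+\le\ka_k$, where $0<\ka_k\to0$. If
$\theta>0$, suppose also that $\al_k^-\ge-\ka_k$. Let $\psi^+$ be the upper
limit of $\al^+_k/\ka_k$.
\begin{enumerate}
\item[(i)] Fix $\xi\in\R^n$, and rotate the coordinates by $O(\ka_k)$ so that
$(\ka_k\xi,1)$ becomes vertical. This replaces $\psi^+$ by
$\psi^++\xi\cdot x+\xi_1x_1\tan^2\theta$.
\item[(ii)] $\LL\psi^+\ge0$ in the viscosity sense.
\end{enumerate}
\end{lem}

The proof rests on two lemmas. The first uses a two-point estimate resembling the inequality
in \cite{CKMR}. Let $P$ be a quadratic form on $\R^n$ with $\Delta P<0$. For
small $\ka>0$ let $d$ be the signed distance from the graph $z=\ka P(x)$, and
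let $N=\nabla d$. On any fixed bounded set,
\begin{equation}\label{dist}
d=z-\ka P+O(\ka^2)\quad\text{in }C^3 .
\end{equation}
Reflection in the mirror $\{d=t\}$ is the map $R_t(X)=X-2(d(X)-t)N(X)$.

Let $\Om$ be a layer over $D_1$ on which $|z|\le K$, let $V\subset D_{1/2}$ be
open, and let $\La\ge1$. Consider pairs $(p,t)$ with $p\in\ov\Om$ over $\ov V$
and $-1\le t<d(p)$. We say that $(p,t)$ {\itshape fails} if the closed ball with
center $R_t(p)$ and radius $\La\ka(d(p)-t)^2$ is not contained in $\Om$.

\begin{lem}\label{mirror}
There are $\La$ and $\ka_0$, depending only on $P$ and $K$, for which the
following holds when $\ka\le\ka_0$. Let $T$ be the supremum of $t$ over failing
pairs. If failing pairs $(p_j,t_j)$ converge to $(p,T)$, then $p$ lies over
$\partial V$.
\end{lem}

\begin{pf}
We take $\La^2\ka\le1$. Constants depend only on $P$ and $K$. We claim first
that
\begin{equation}\label{trans}
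\nu\cdot N>0\quad\text{at each }p'\in M\text{ over }V\text{ with }d(p')\ge T.
\end{equation}
Put $t=d(p')$. If $\nu\cdot N<0$, then $p'+sN\in\Om$ and $p'-sN/2\notin\Om$ for
small $s>0$. So $(p'+sN,t+s/4)$ fails, contrary to the definition of $T$. If
$\nu\cdot N=0$, take a curve $\gamma$ in $M$ with $\gamma(0)=p'$, $\gamma'(0)=N$
and $d(\gamma(s))=t+s$. Its normal projection to $\{d=t\}$ has zero velocity at
$s=0$, and hence $|R_t\gamma(s)-\gamma(-s)|=O(s^3)$. For small $s>0$ this is
less than $\La\ka s^2$. So $(\gamma(s),t')$ fails for some $t'>t$, again a
contradiction. This proves (\ref{trans}).

Suppose now that $p$ lies over $V$. Choose $q_j\notin\Om$ in the ball of
$(p_j,t_j)$; we may assume $q_j\to q$. If $d(p)=T$, then $q=p\in M$ and
$(p_j-q_j)/|p_j-q_j|\to N$. This gives $\nu\cdot N\le0$ at $p$, contrary to
(\ref{trans}). So $d(p)>T$.

Write $R=R_T$, $s=d-T$ and $\eta=\La\ka s^2$. The function
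$$
F(p',q')=\tfrac12|q'-R(p')|^2-\tfrac12\eta(p')^2
$$
is nonnegative for $p'\in\ov\Om$ near $p$ and $q'\notin\Om$ near $q$, and it
vanishes at $(p,q)$. We have
\begin{align*}
DR(v)&=v-2(N\cdot v)N-2s\,D^2d\,v,\\
D^2R(v,v)&=-2D^2d(v,v)N-4(N\cdot v)\,D^2d\,v-2s\,D^3d(v,v,\cdot).
\end{align*}
The first order conditions show that $q\in M$, with outward normal
$\zeta=(q-R(p))/\eta$, and that $p\in M$, with outward normal $\nu$ a positive
multiple of $DR^{\,t}\zeta+\nabla\eta$. In particular
$\zeta=\nu-2\nu_ze+O(\La\ka)$.

Let $v_1,\dots,v_n$ be an orthonormal basis of $T_pM$. Then
$\zeta\cdot DR(v_i)=-\partial_{v_i}\eta$. The map $DR$ is within $O(\ka s)$ of
an isometry, and $|\nabla\eta|^2=O(\ka s)$. So the projections of the $DR(v_i)$
to $T_qM$ are orthonormal up to $O(\ka s)$, and $T_qM$ has an orthonormal basis
$w_i$ with
$$
|w_i-DR(v_i)|^2\le(\partial_{v_i}\eta)^2+C\ka^2s^2 .
$$
Differentiate $F$ twice along the pair of geodesics of $M$ with velocities
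$(v_i,w_i)$, and sum over $i$. The accelerations sum to zero at both points,
since $M$ is minimal. We obtain
$$
0\le\sum_i\Big(|w_i-DR(v_i)|^2-(\partial_{v_i}\eta)^2
-\eta\,\zeta\cdot D^2R(v_i,v_i)\Big)-\eta\,\Delta_M\eta ,
$$
and therefore
\begin{equation}\label{second}
\Delta_M\eta+\sum_i\zeta\cdot D^2R(v_i,v_i)\le C\ka/\La .
\end{equation}

Regard $P$ as a function on $\R^{n+1}$ independent of $z$. By (\ref{dist}),
\begin{align*}
\Delta_M\eta&=2\La\ka(1-\nu_z^2)+O(\La\ka^2),\\
\sum_i\zeta\cdot D^2R(v_i,v_i)
&=-2\ka\nu_z\big(\Delta P-D^2P(\nu,\nu)\big)-4\ka\nu_zD^2P(\nu,\nu)+O(\La\ka^2).
\end{align*}
Since $|D^2P(\nu,\nu)|\le|D^2P|(1-\nu_z^2)$, inequality (\ref{second}) becomes
$$
(\La-|D^2P|)(1-\nu_z^2)+\nu_z|\Delta P|\le C/\La .
$$
By (\ref{trans}), $\nu_z\ge-C\ka$. If $\La\ge|D^2P|+|\Delta P|$, the left side
is therefore at least $|\Delta P|-C\ka$. For large $\La$ this is a
contradiction. \qed
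\end{pf}

The second lemma compares slanted chords with vertical ones. Its gradient
estimate follows the method of Korevaar \cite{Ko}.

\begin{lem}\label{slant}
Let $\Om$ be a layer over $D_r$ with $|z|\le Kr$ and $\al^+\le t$, where
$K\ge1$. Let $p\in\ov\Om$ and $q\notin\Om$ lie over $D_{r/2}$, with
$\ell=z(p)-z(q)>0$ and $|x(p)-x(q)|\le\sigma\ell$. Then
$$
\tfrac12\big(z(p)+z(q)\big)\le t+C(n,K)\,\sigma r .
$$
\end{lem}

\begin{pf}
Scale so that $r=1$, and put $w=z-t$. By (\ref{mid}), $w\le2K$ on $\Om$. If
$(x,t+s)\in\Om$ with $s>0$, then the segment $\{x\}\times(t-s,t+s)$ lies in
$\ov\Om$. The same is true of nearby segments, so it lies in $\Om$. Hence
$\nu_z\ge0$ where $w>0$. Since $\Delta_M\nu_z=-|A_M|^2\nu_z$ and $M$ contains no
vertical segment, the strong maximum principle gives $\nu_z>0$ there. Increasing
$t$ slightly, we may assume $\nu_z>0$ on $M\cap\{w\ge0\}$.

Put $b=1/(8K)$, $B=8n/b^2$, and
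$$
\varphi=\tfrac12-|x|^2+bw,\qquad f=w(\exp(B\varphi)-1).
$$
At a point of $M$ with $w\ge0$ and $\nu_z\le b/8$ we have
$$
\nabla_Mw\cdot\nabla_M\varphi=b(1-\nu_z^2)+2\nu_z\,x\cdot\nu\ge b/2 .
$$
So $|\nabla_M\varphi|\ge b/2$ there. Also $\Delta_M\varphi\ge-2n$, and hence
$$
\Delta_Mf=B\exp(B\varphi)\big(w(B|\nabla_M\varphi|^2+\Delta_M\varphi)
+2\nabla_Mw\cdot\nabla_M\varphi\big)>0 .
$$
On $M\cap\{w\ge0\}$ the function $f/\nu_z$ is positive only where $|x|^2<3/4$.
At a positive maximum, $\Delta_Mf\le(f/\nu_z)\Delta_M\nu_z\le0$, so $\nu_z>b/8$.
Thus $f\le C\nu_z$, and $w\le C\nu_z$ over $D_{1/2}$.

Let $u(x)=\max(z^+(x)-t,0)$. This function is continuous, and $M\cap\{w>0\}$ is
the graph of $t+u$ over $\{u>0\}$. We have shown that $u|\nabla u|\le C$, so
$u^2$ is Lipschitz on $D_{1/2}$. Suppose $w(p)+w(q)>0$, since otherwise there is
nothing to prove. Then $u(x(p))\ge w(p)>0$ and $u(x(q))\le|w(q)|$. Therefore
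$$
\ell\,(w(p)+w(q))=w(p)^2-w(q)^2\le C\sigma\ell ,
$$
which is the assertion. \qed
\end{pf}

\noindent{\bf Proof of Lemma \ref{sub}:}
Let $Z=\{x\in U\mid x_1\tan\theta=0\}$; if $\theta=0$, then $Z=U$. Away from $Z$
the layer is given by $-\tilde u_k<z<u_k$, where $u_k$ and $\tilde u_k$ solve
the minimal surface equation and converge smoothly to $|x_1|\tan\theta$. So
$\al_k^+=(u_k-\tilde u_k)/2$ solves a linear equation whose operator tends to
$\LL$. Hence $\al_k^+/\ka_k\to\psi^+$ smoothly off $Z$, and $\LL\psi^+=0$ there.

To prove (i) off $Z$, consider a chord parallel to $(\ka_k\xi,1)$, with ends on
$M_k$, midpoint $(x,m)$ and vertical extent $2l$. Then
$m+l=u_k(x+\ka_kl\xi)$ and $m-l=-\tilde u_k(x-\ka_kl\xi)$, so
$$
m=\al^+_k(x)+\ka_k\xi_1x_1\tan^2\theta+o(\ka_k).
$$
The new height function is $z+\ka_k\xi\cdot x+O(\ka_k^2)$, and (i) follows. For
$x_0\in Z$, apply Lemma \ref{slant} on $D_r(x_0)$ with $K=1+\tan\theta$ and
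$\sigma=\ka_k|\xi|$. It shows that the new upper limit at $x_0$ is at most
$$
\max_{\ov{D_r(x_0)}}\psi^++\xi\cdot x_0+C|\xi|r .
$$
Letting $r\to0$ gives one inequality in (i). Exchanging the two coordinate
systems gives the other.

To prove (ii), suppose that a quadratic polynomial $P$ with $\LL P<0$ touches
$\psi^+$ from above at a point of $Z$. By translating, rescaling and using (i),
we may assume that the point is $0$, that $\ov{D_1}\subset U$, and that $P$ is a
quadratic form. Put $g(x)=|x|^2+|x_1|\tan\theta$. We can change $P$ so that, for
some $c>0$,
\begin{equation}\label{touch}
\Delta P<0,\qquad\psi^+(0)=0,\qquad\psi^+\le P-cg\quad\text{near }0 .
\end{equation}
If $\theta=0$, add a small multiple of $|x|^2$. If $\theta>0$, then $P-\psi^+$
is a nonnegative strict supersolution on each side of $Z$. By Hopf's barrier it
is at least $c'|x_1|$ near $0$, for some $c'>0$. So we may add $|x|^2-Bx_1^2$
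with $B$ large.

Passing to a subsequence and translating horizontally by $o(1)$, we arrange that
$\al_k^+(0)=o(\ka_k)$. Fix a small $\rho$, and apply Lemma \ref{mirror} with
$\ka=\ka_k$ and $V=\{g<\rho^2\}$. Below, $k$ is large and the constants do not
depend on $\rho$ or $k$. On the $z$-axis we have $d=z$ and $N=e$, so
$T\ge\al_k^+(0)$. Hence there is a failing pair $(p,t)$ with $t\ge-o(\ka)$ and
with $y=x(p)$ as close to $\partial V$ as we wish.

Over $\ov V$ the layer has $|z|\le C\rho^2$, so $s=d(p)-t\le C\rho^2$. Also
$|N(p)-e|\le C\ka\rho$. Failure gives a point $q\notin\Om_k$ with
$|q-p+2sN(p)|\le\La\ka s^2$. The pair $p,q$ has slant $\sigma\le C\ka\rho$, and
by (\ref{dist}),
\begin{equation}\label{low}
\tfrac12\big(z(p)+z(q)\big)\ge\ka\big(P(y)-C\rho^4-o(1)\big).
\end{equation}
Let $r=c_1\rho^2$, with $c_1=c_1(\theta)$ so small that
$\rho^2/2\le g\le2\rho^2$ on $D_r(y)$. Over this ball the layer has $|z|\le Cr$,
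and by (\ref{touch}),
$$
\al_k^+\le\ka\big(P(y)+C\rho^3-c\rho^2/2+o(1)\big).
$$
Lemma \ref{slant} gives the same bound, with a larger $C$, for the left side of
(\ref{low}). Letting $k\to\infty$ we get $c\rho^2\le C\rho^3$, which is false
for small $\rho$. \qed

\section{Symmetry}

Lemma \ref{sub} treats $\al^+$ and $\al^-$ separately, and for $\theta=0$ it
allows any number of sheets. With two sheets, the two limits coincide.

\begin{thm}\label{harm}
Suppose $\Om_k\to W_\theta$ over $U$, and that the boundaries $M_k$ converge to
$C_\theta$ as varifolds in $U\times\R$. Suppose $\pm\al_k^\pm\le\ka_k$, where
$0<\ka_k\to0$. Then, along a subsequence, the upper limits of
$\pm\al_k^\pm/\ka_k$ are $\pm\psi$, where $|\psi|\le1$ and $\LL\psi=0$ in $U$.
\end{thm}

The difficulty is that for $\theta=0$ the necks may become dense in $U$. We
overcome it with an oscillation estimate. For a ball $D\subset\R^n$ of radius
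$r$ and a layer $\Om$ over it, put
$$
G(D)=\sup_D\al^+-\inf_D\al^-,\qquad H(D)=\sup_Dz^+-\inf_Dz^-,\qquad
h(D)=H(D)/r .
$$
All three are taken to be $0$ if $\Om$ is empty over $D$. By (\ref{mid}),
$0\le G\le H$. Call $D$ {\itshape two-sheeted} if the volume of $M$ over $D$ is
at most $\frac52|D|$. We write $\la D$ for the concentric ball of radius
$\la r$. Fix $\la=\la(n)\le1/8$ so small that, whenever $|v|\le1$ and
$|y|\le\la$, the means of $v$ over $D_{1/4}$ and $D_{1/4}(y)$ differ by at most
$1/8$.

\begin{lem}\label{osc}
There are $\delta_0>0$ and $\gamma<1$, depending only on $n$, such that
$G(\la D)\le\gamma\,G(D)$ whenever $D$ is two-sheeted and $h(D)\le\delta_0$.
\end{lem}

We will descend through a chain of balls, losing little of $G$, until the sheets
separate. Call $D$ {\itshape wide} if $H(\la D)\ge H(D)/2>0$. When $H(D)>0$, put
$$
E(D)=\frac{r^{2-n}}{H(D)^2}\int_{M\cap(\frac12D\times\R)}|\nabla_Mz|^2 .
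$$
Since $z$ is harmonic on $M$, Caccioppoli's inequality gives $E(D)\le C(n)$ for
two-sheeted $D$. The next lemma is one step of the descent.

\begin{lem}\label{step}
There are $C_*\ge1$ and $\delta,\mu>0$, depending only on $n$, with the
following property. Let $D$ be two-sheeted, of radius $r$, and suppose that for
some $\ka>0$,
$$
h(D)\le\delta,\qquad G(D)-G(\la D)\le\ka,\qquad G(D)\ge2C_*\ka .
$$
Then there is a ball $D'\subset D$, of radius in $[\mu r,r/2]$, such that $D'$
and $\frac12D'$ are two-sheeted and:
\begin{enumerate}
\item[(a)] $G(D')-G(\la D')\le\ka/2$ and $G(D')\ge G(D)-C_*\ka$;
\item[(b)] $D'$ is wide or $h(D')\le h(D)$;
\item[(c)] if $D$ is wide, then $D'$ is wide and $E(D')\le E(D)/2$.
\end{enumerate}
\end{lem}

\begin{pf}
Take $C_*=4^{n+2}$. Consider any layers $\Om_k$ over $D=D_1$ and numbers $\ka_k$
satisfying the hypotheses, with $H_k=H_k(D)\to0$. It suffices to find one ball
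$D'$ that works for infinitely many $k$. The existence of $\delta$ and $\mu$
then follows by contradiction.

Translate vertically so that $\sup_D\al_k^+=0$. Then $|z|\le H_k$ on $\Om_k$,
and $\ka_k\le G_k(D)\le H_k$. Since $G_k(\la D)>0$, the layer is nonempty over
$\la D$. By monotonicity and the constancy theorem, a subsequence of the $M_k$
converges to $D\times\{0\}$ with multiplicity one or two. So each fixed smaller
ball is two-sheeted for large $k$, and each point of $D\times\{0\}$ is a limit
of points of $\Om_k$.

Let $\psi_1,\psi_2,v_1,v_2$ be the upper limits of
$$
\al^+_k/\ka_k,\qquad(\inf_D\al_k^--\al_k^-)/\ka_k,\qquad z_k^+/H_k,\qquad
-z_k^-/H_k .
$$
By Lemma \ref{sub}, applied to $\Om_k$ and to a mirror image of it, the $\psi_i$
are subharmonic. They are nonpositive, and each is at least $-1$ at some point
of $\ov{\la D}$. The mean value inequality on the ball of radius $1/2$ about
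that point gives $\int_{D_{1/4}}|\psi_i|\le|D_{1/2}|$. Hence
$$
S=\{x\in D_{1/4}\mid\psi_1(x)+\psi_2(x)>-C_*\}
$$
has measure at least $\frac78|D_{1/4}|$. For $x_0\in S$ and $D'=D_\rho(x_0)$,
\begin{align*}
\limsup_k\frac{G_k(D')-G_k(\la D')}{\ka_k}
&\le\sum_i\Big(\max_{\ov{D'}}\psi_i-\psi_i(x_0)\Big),\\
\liminf_k\frac{G_k(D')-G_k(D)}{\ka_k}&\ge\psi_1(x_0)+\psi_2(x_0).
\end{align*}
By upper semicontinuity, (a) holds if $\rho$ is small and then $k$ is large.

The $v_i$ are also subharmonic, because a strict supersolution of the minimal
surface equation cannot touch $M_k$ from above. We have $|v_i|\le1$, and
$v=v_1+v_2$ satisfies $0\le v\le1$. As before,
\begin{equation}\label{heights}
v(x_0)\le\liminf_k\frac{H_k(\la D')}{H_k},\qquad
\limsup_k\frac{H_k(D')}{H_k}\le\max_{\ov{D'}}v_1+\max_{\ov{D'}}v_2 ,
\end{equation}
and the last sum tends to $v(x_0)$ as $\rho\to0$.

Suppose first that $v>0$ on a subset of $S$ of positive measure. Project the
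measure $|\nabla_{M_k}z|^2\,d\mathcal H^n$ on $M_k\cap(D_{1/2}\times\R)$ to
$D_{1/2}$, normalize it to have mass one unless it vanishes, and pass to a weak
limit $m$. At almost every point $m$ has finite upper density. Choose such a
point $x_0\in S$ with $v(x_0)>0$. For small $\rho$ and large $k$,
(\ref{heights}) shows that $D'$ is wide and that
$$
E_k(D')\le C\rho^2E_k(D),
$$
with $C$ independent of $\rho$. This gives (b) and (c).

Suppose instead that $v=0$ almost everywhere on $S$. The mean of $v$ over
$D_{1/4}$ is then at most $1/8$. If $D$ were wide for infinitely many $k$, there
would be $y_1,y_2\in\ov{\la D}$ with $v_1(y_1)+v_2(y_2)\ge1/2$. By the mean
value inequality and the choice of $\la$, the mean of $v$ would be at least
$1/4$. So (c) is vacuous for large $k$.

Let $x_0\in S\cap\{v=0\}$ be a density point of $\{v=0\}$. By (a),
$G_k(D)/2\le G_k(D')\le H_k(D')$. Using (\ref{heights}) and letting $\rho\to0$,
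we get $G_k(D)/H_k\to0$. By (\ref{mid}), $|z_k^++z_k^-|\le2G_k(D)$ on lines that
meet $\Om_k$, so $v_1=v_2=v/2$. Since $x_0$ is a density point, the mean value
inequality gives
$$
\max_{\ov{D_\rho(x_0)}}v\le o(1)\max_{\ov{D_{2\rho}(x_0)}}v\qquad(\rho\to0).
$$
So the left side is $o(\rho)$. By (\ref{heights}), $h_k(D')\le h_k(D)$ for small
$\rho$ and large $k$, which is (b). \qed
\end{pf}

\noindent{\bf Proof of Lemma \ref{osc}:}
Let $\gamma=1-1/(4C_*)$. Suppose there is a sequence of counterexamples with
$h(D)\to0$; we omit its index. Put $\ka=G(D)/(4C_*)>0$. Starting from $D^0=D$,
apply Lemma \ref{step} to $D^j$ and $2^{-j}\ka$ to obtain $D^{j+1}$, for as long
as $h(D^j)\le\delta$. By (a),
\begin{equation}\label{chain}
G(D^j)-G(\la D^j)\le2^{-j}\ka,\qquad H(D^j)\ge G(D^j)\ge2C_*\ka .
\end{equation}
The radii decrease geometrically, so there is a first $J$ with $h(D^J)>\delta$.

Each step multiplies $h$ by at most $1/\mu$. By (b), $h$ does not increase
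before the first wide ball, and by (c) all later balls are wide. Since
$h(D^0)\to0$, the number of wide balls tends to infinity along our sequence.
Therefore $J\to\infty$, the ball $D^J$ is wide, and $E(D^J)\to0$.

Rescale $D^J$ to $D_1$ and translate vertically, so that $|z|\le\delta/\mu$.
Over $D_{1/2}$ a subsequence of the hypersurfaces converges to a stationary
integral varifold with horizontal tangent planes. Such a varifold is a sum of
horizontal copies of $D_{1/2}$. There are at most two, because $\frac12D^J$ is
two-sheeted. There are two at different heights, because
$H(\la D^J)\ge\delta/2$.

By Allard's theorem, over $D_{1/3}$ the layer is eventually the region between
two graphs with small gradient. There $\al^+=\al^-$ is half the difference of
two solutions of the minimal surface equation, so it solves a uniformly elliptic
equation. The solution $\sup_{D^J}\al^+-\al^+$ is nonnegative, and by
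(\ref{chain}) its infimum over $\la D^J$ is at most $2^{-J}\ka$ in the original
scale. Harnack's inequality gives $G(\la D^J)\le C2^{-J}\ka$. For large $J$ this
contradicts (\ref{chain}). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{harm}:}
Denote the two upper limits by $\psi^+$ and $-\psi^-$. By Lemma \ref{sub},
$\psi^+$ is a subsolution and $\psi^-$ is a supersolution. By (\ref{mid}),
$-1\le\psi^-\le\psi^+\le1$. It remains to show that they are equal.

If $\theta>0$, then $\psi^+-\psi^-$ is a nonnegative subsolution that vanishes
off a hyperplane. By the mean value inequality it vanishes everywhere. If
$\theta=0$, fix $J$ and a ball $D$ centered at $x$ with $\ov D\subset U$. For
large $k$, Lemma \ref{osc} applies to $D,\la D,\dots,\la^{J-1}D$, so
$G_k(\la^JD)\le2\gamma^J\ka_k$. Hence $\psi^+(x)-\psi^-(x)\le2\gamma^J$ for
every $J$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{euclid}:}
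The hypersurface $M$ separates $\R^{n+1}$ into two components. If $\theta=0$,
the chain mod $2$ of a tangent cone is zero. By White's theorem, the volume
fraction of either component in the ball $B_R$ is then close to $0$ or $1$ for
large $R$. By continuity in $R$, it tends to $0$ for one component, which we
call $\Om$. If $\theta>0$, the convergence is smooth away from the axis of the
cone, and in the same way one component $\Om$ has volume fraction tending to
$2\theta/\pi$. In both cases there are rotations $O_R$ such that
$R^{-1}O_R^{-1}M\to C_\theta$ as varifolds and
$R^{-1}O_R^{-1}\ov\Om\to W_\theta$ locally in the Hausdorff sense, as
$R\to\infty$. Put $e_R=O_Re$.

Let $L$ be an affine function with $|\nabla L|=1$. Define $a(L,R)$ as the least
$a\ge0$ such that
$$
\pm L\big(\tfrac12(p+q)\big)\le aR
$$
whenever $p\in\Om\cap B_R$, $q\in B_R\setminus\ov\Om$ and
$p-q=\pm|p-q|\nabla L$. Since $p$ and $q$ range over open sets, $a$ is lower
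semicontinuous in $L$. The convergence just described gives
$a(e_R\cdot X,R)\to0$. Fix $\beta>0$ so small that the unit vectors within
$\beta$ of $e$ are not horizontal and lie outside $W_\theta$. Call $L$
{\itshape admissible} at scale $R$ if $\nabla L$ is within $\beta$ of
$\pm e_R$.

We first observe that
\begin{equation}\label{align}
\begin{gathered}
\text{if $R_k\to\infty$, $L_k$ is admissible at scale $R_k$, and
$a(L_k,R_k)\to0$,}\\
\text{then }\min_\pm|\nabla L_k\pm e_{R_k}|\to0\text{ and }L_k(0)/R_k\to0 .
\end{gathered}
\end{equation}
Indeed, rotate, rescale, and pass to a subsequence along which the gradients
converge to a multiple of some $(\xi,1)$. Lines in this direction meet
$W_\theta$ in segments, possibly points, whose midpoints fill the hyperplane
$z=\xi_1x_1\tan^2\theta$. By (\ref{mid}), the zero sets of the $L_k$ converge to
this hyperplane. It must then be perpendicular to $(\xi,1)$, and so $\xi=0$.

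We claim that there are $\tau\in(0,1)$, $C$, $\ve_0$ and $R_0$ with the
following property. If $R\ge R_0$, $0<\ve\le\ve_0$, $L$ is admissible at scale
$R$, and $a(L,R)\le\ve$, then some $L'$ admissible at scale $\tau R$ satisfies
\begin{equation}\label{improve}
a(L',\tau R)\le\ve/2,\qquad|L'-L|\le C\ve R\quad\text{on }B_R .
\end{equation}
It suffices to verify this, with $\tau$ and $C$ depending only on $n$ and
$\theta$, along a subsequence of any sequence with $R_k\to\infty$ and
$\ve_k\to0$. Rescale by $R_k$. By (\ref{align}) we can choose coordinates in
which $\pm L_k=z$ and the rescaled sets $\ov\Om$ still converge to $W_\theta$.
The parts of the rescaled $\Om$ in $D_{r_0}\times(-\frac12,\frac12)$, where
$r_0=\frac14\cos\theta$, are layers with $\pm\al_k^\pm\le\ve_k$.

Theorem \ref{harm} gives a solution $\psi$ with $|\psi|\le1$. Its first two
derivatives near $0$ are bounded in terms of $n$ and $\theta$. By Lemma
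\ref{sub}(i), applied to both midpoint functions, a rotation and a vertical
translation of size $O(\ve_k)$ remove the affine part of $\psi$ at $0$. Let
$L'_k$ be the new height function. The new limit is $O(|x|^2)$, so
$a(L'_k,\tau R_k)\le C\tau\ve_k$ for large $k$. Also $L_k'$ is admissible at
scale $\tau R_k$, because $W_\theta$ is a cone. Choosing $C\tau\le1/2$ proves
the claim.

Now put $R_i=\tau^{-i}R_0$. For large $j$, start from $e_{R_j}\cdot X$ at scale
$R_j$ and apply (\ref{improve}) repeatedly. We obtain $L_{j,i}$, admissible at
scale $R_i$ for $0\le i\le j$, with $a(L_{j,i},R_i)\le2^{i-j}\ve_0$. For fixed
$i$ we have $L_{j,i}-L_{j,0}\to0$ as $j\to\infty$. If $R_0$ is large and $\ve_0$
is small, then $|L_{j,0}(0)|\le R_0$ by (\ref{align}). So a subsequence of the
$L_{j,0}$ converges to some $L$, and $a(L,R_i)=0$ for every $i$.

It follows that, with each of its points, $\Om$ contains the open segment
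joining that point to its mirror image in $\{L=0\}$. So each line perpendicular
to $\{L=0\}$ meets $\Om$ in an interval centered on this hyperplane, or not at
all. By (\ref{align}), $\pm e_{R_i}\to\nabla L$, so these intervals are bounded.
As in Lemma \ref{slant}, $\nu\cdot\nabla L>0$ on $M\cap\{L>0\}$. Thus $M$ is a
bigraph.

If $\theta>0$, the same argument applies to the other component, with
$\pi/2-\theta$ in place of $\theta$. The normals of the two mirrors are limits
of the normals of the two bisectors of $O_{R_i}C_\theta$, so they are
perpendicular. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{sphere}:}
After a rotation, the cones over the $\Sigma_k$ converge to some $C_\theta$. As
above, they bound open cones $\Om_k$ which, for large $k$, are layers over
$D_2\setminus\{0\}$ with $\Om_k\to W_\theta$. For a unit vector $v$ with
$|v-e|\le\beta$, let $a_k(v)$ be the least $a\ge0$ such that
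$\pm\al_k^\pm\le a|x|$ in linear orthonormal coordinates with $v$ vertical. This
function is lower semicontinuous, so it has a minimum $\ka_k$ at some $v_k$. We
have $\ka_k\le a_k(e)\to0$, and the proof of (\ref{align}) gives $v_k\to e$.
Rotate so that $v_k=e$.

Suppose that $\ka_k>0$ for infinitely many $k$. Theorem \ref{harm}, applied with
$2\ka_k$, gives a bounded solution $\psi$ on $D_2\setminus\{0\}$ that is
homogeneous of degree one. The singularity is removable, so $\psi$ is linear. By
Lemma \ref{sub}(i), a rotation of size $O(\ka_k)$ replaces $\psi$ by $0$. The
new vertical vectors $v_k'$ satisfy $a_k(v'_k)=o(\ka_k)$, contrary to
minimality. Hence $\ka_k=0$ for large $k$, and the cone is a bigraph as before.
\qed

\vspace{.17in}
\noindent{\bf Surfaces of area close to $8\pi$ in the three-sphere:}

We finish by proving Theorem \ref{gap}. Let $\Sigma_k\subset S^3$ be closed
embedded minimal surfaces with genus tending to infinity and area at most
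$8\pi+o(1)$. A subsequence converges to a stationary integral varifold $V$. The
cone over $V$ has density at most $2$ at its vertex, and hence everywhere.

The link of a tangent cone of $V$ is a finite geodesic net with integer
multiplicities \cite{AA}. By White's theorem it is a cycle mod $2$, so two or
four arcs, counted with multiplicity, meet at each vertex. Their unit tangents
sum to zero, and therefore form opposite pairs. Thus each tangent cone is a
plane or a sum of two planes. If all were planes, Allard's theorem would bound
the genus. So $V$ has a point of density $2$. The cone over $V$ is invariant
under translation in the direction of that point, and hence $V$ is a sum of two
great spheres. By Theorem \ref{sphere}, $\Sigma=\Sigma_k$ is a bigraph for large
$k$. We take its mirror to be $z=0$. By construction, the poles $\pm e$ are not
on $\Sigma$.

Next we show that the first eigenvalue is $2$. It suffices to consider
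eigenfunctions that are odd or even under the reflection. An odd one has
eigenvalue at least $2$, since $z$ is a positive Dirichlet eigenfunction on
$\Sigma\cap\{z>0\}$ with eigenvalue $2$. For the even ones we must show that
$$
Q(\phi)=\int_\Sigma|\nabla\phi|^2-2\phi^2
$$
is not negative definite on any two-dimensional space of smooth even functions.
We identify $Q$ with a mixed volume; compare Izmestiev \cite{Iz} for the
analogous argument on graphs of polytopes.

Write $x=\rho\,\omega$ on $\Sigma$, with $\rho>0$ and $\omega\in S^2$. The map
$\omega$ is injective on $\Sigma^+=\Sigma\cap\{z\ge0\}$, and its Jacobian is a
nonvanishing multiple of $\nu_z$. The surface meets the mirror orthogonally, and
by Hopf's lemma $\nu_z$ vanishes there to exactly first order. Near such a point
take coordinates $(s,z)$ on $\Sigma$ with $s$ even. Smooth even functions are
smooth functions of $(s,z^2)$, and $(s,z^2)\mapsto\omega$ is a local
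diffeomorphism. So every smooth even function has the form
$\phi=\rho\,f(\omega)$ with $f\in C^\infty(S^2)$.

The equation $\Delta x=-2x$ gives
$$
\Delta\rho+2\rho=\rho|\nabla\omega|^2,\qquad
\operatorname{div}(\rho^2\nabla\omega)=-\rho^2|\nabla\omega|^2\omega .
$$
Let $\sigma$ be the push-forward under $\omega$ of
$\rho^2\sum_i\partial_i\omega\otimes\partial_i\omega\,dA$, where $\partial_i$ is
an orthonormal frame. This is a nonnegative symmetric tensor measure on $S^2$.
The second equation says that it is divergence free. The first gives
\begin{equation}\label{form}
Q(\rho f(\omega))=\int_{S^2}\sigma(\nabla f,\nabla f)-f^2\operatorname{tr}\sigma .
\end{equation}

Suppose for the moment that $\sigma$ is smooth and positive definite. Its
cofactor tensor satisfies the Codazzi equation, and so equals $\nabla^2u+uI$,
where $u$ is the support function of a convex body $K$. The right side of
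(\ref{form}) is then $-6V(f,f,K)$, where $V(\cdot,\cdot,\cdot)$ is the mixed
volume. By the Alexandrov--Fenchel inequality \cite{Sn}, $V(f,f,K)$ is not
positive definite on any two-dimensional subspace of $C^\infty(S^2)$. In general
we approximate $\sigma$ by averaging over small rotations and adding a small
multiple of the metric. Definiteness on a fixed two-dimensional space is an open
condition, so the conclusion passes to the limit. Hence the first eigenvalue
is $2$.

The area bound now follows by Hersch's method, as in \cite{KKMS}. The surface
$\Sigma^+$ is a compact planar domain with boundary, so it has a conformal
embedding $\Phi$ onto a proper closed subdomain of $S^2$. After a M\"obius
transformation, $\Phi$ has mean zero. Its components, extended evenly to
$\Sigma$, are test functions for the first eigenvalue. Therefore
$$
2\operatorname{Area}(\Sigma)\le\int_\Sigma|\nabla\Phi|^2
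=4\operatorname{Area}(\Phi(\Sigma^+))<16\pi .
$$
Since the sequence $\Sigma_k$ was arbitrary, the first statement of Theorem
\ref{gap} follows.

Finally, suppose that the areas of closed embedded minimal surfaces $\Sigma_k$
decrease strictly to $8\pi$. By the first statement their genus is bounded. The
space of such surfaces of a given genus is smoothly compact \cite{ChS}, so a
subsequence converges smoothly to a minimal surface of area $8\pi$. By the
\L ojasiewicz--Simon inequality \cite{Si}, all minimal surfaces smoothly close
to it have the same area. This contradiction completes the proof. \qed

\end{document}
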